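\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\rank}{rank}

\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}[prop]{Definition}
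\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}

\begin{document}

\title[Tate--Shafarevich groups and finite orthogonal groups]
{Tate--Shafarevich groups of cyclic twists and the finite orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $E/\Q$ be an elliptic curve and let $n\geq 3$ be a power of a prime $\ell$. Suppose that the Galois group of $\Q(\mu_n)$ acts on $E[\ell]$ as $SL_2(\ell)$. We find the limiting distribution of the whole $\ell$-primary Tate--Shafarevich group of the twist of $E$ by a random Dirichlet character of order $n$. It is the distribution of the unipotent part of a large random orthogonal matrix over $\F_\ell$ if $\ell$ is odd, and of a large random symplectic matrix if $\ell=2$. We also show that the measures which Fulman, Saxl and Tiep attached to the orthogonal groups over $\F_2$ are the limit laws for explicit families of quartic twists. The results are unconditional.
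\end{abstract}

\maketitle

\section{Introduction}

Cohen and Lenstra \cite{CL} proposed that, for an odd prime $\ell$, the $\ell$-part of the class group of an imaginary quadratic field should be regarded as a random partition. Their measure also describes the unipotent Jordan blocks of a random element of $GL_N(\ell)$ as $N\to\infty$ (see \cite{F2}). Analogous predictions for elliptic curves were made in \cite{De}, \cite{PR} and \cite{BKLPR}, and for quadratic twists there is the following theorem.

\begin{theorem} {\rm (Smith \cite{S1}, \cite{S2})}
Let $E/\Q$ be an elliptic curve with $E(\Q)[2]=0$, and let $r_k$ be the $2^k$-Selmer rank of its twist by a random nonzero integer of absolute value at most $H$. As $H\to\infty$, the sequence $r_1,r_2,\ldots$ converges in distribution to a Markov chain, in which $r_{k+1}$ is the corank of a uniformly chosen alternating $r_k\times r_k$ matrix over $\F_2$.
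\end{theorem}

Knowing the whole partition, and not only its number of parts, matters in applications. It is what shows that almost all of these twists have rank at most one.

The other finite classical groups have their own measures on partitions. Those of the symplectic and orthogonal groups were studied by Fulman \cite{F1} in odd characteristic. In even characteristic they were found by Fulman and Guralnick \cite{FG} and by Fulman, Saxl and Tiep \cite{FST}. The authors of \cite{FST} speculated that their measures would occur in number theory, as an orthogonal version of the Cohen--Lenstra heuristics. The number of parts of their partitions has since appeared as a Selmer rank \cite{PR}, \cite{KMR}, \cite{FLR}. We know of no family over a number field for which the partition itself has been shown to occur.

A natural place to look is among the twists of an elliptic curve by characters of order $n\geq 3$, which govern its arithmetic over cyclic fields. For prime $n$, Klagsbrun, Mazur and Rubin \cite{KMR} found the law of the first Selmer rank in a non-standard ordering of the characters. Keliher and Park \cite{KP} obtained it in a natural ordering under the extended Riemann hypothesis. The higher Selmer ranks depend on Cassels--Tate pairings which are symmetric and alternating in turn. Smith \cite{S2} explains that his method reaches the alternating pairings but not the diagonal terms of the symmetric ones. He leaves open even the expectation, made precise in \cite{DFK}, that almost all of these twists have rank zero. Diagonal terms of this kind are treated, for certain special families of cubic twists, in the recent preprint \cite{Cub}.

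In this paper we determine the full distribution, for characters ordered by conductor. Let $n$ be a power of $\ell$, let $\zeta=e^{2\pi i/n}$, and suppose that the mod $\ell$ representation of $E$ is surjective. The $\ell$-primary Tate--Shafarevich group of the twist $E^\chi$ is a module over $\Z_\ell[\zeta]$, so if it is finite it is described by a partition $\lambda$. For odd $\ell$ we prove (Theorem \ref{main}) that almost always the rank is zero and this group is finite, and that $\lambda$ follows the measure of the orthogonal groups over $\F_\ell$. One consequence is that the order of the group is a nonsquare for exactly half of the twists. For $\ell=2$, if the discriminant of $E$ is not a square in $\Q(\zeta)$, the same holds with the measure of the groups $Sp_{2N}(2)\cong O_{2N+1}(2)$. The measures of \cite{FST}, for $\Omega^{\pm}_{2N}(2)$ and its non-trivial coset, appear in subfamilies where a certain quadratic form vanishes on all of the local conditions (Theorem \ref{main2}). Examples are given by quartic twists of $y^2=x^3+4$ and $y^2=x^3+2$.

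From Smith we take the idea of summing over cubes of twists. However we do not treat the Cassels--Tate pairings one at a time. We present the Selmer group by a single skew-Hermitian matrix, defined on a whole product set of twists, and prove that it is equidistributed by Weyl differencing. The key step is a reciprocity law, which expresses an iterated difference of the matrix, diagonal included, through a Frobenius element in a Heisenberg extension. Skew-Hermitian presentations and the use of auxiliary primes come from work of Mazur and Rubin \cite{MR1}, \cite{MR2}, \cite{MR3}. Governing fields for the first Cassels--Tate pairing of quadratic twists were used by Smith \cite{S0} and Morgan \cite{Mo}. Our Heisenberg extensions have large discriminant, and the Chebotarev theorem for almost all fields of Lemke Oliver and Smith \cite{LOS} lets us handle them without the Riemann hypothesis.

Section \ref{cohom} contains the algebra, including the presentation and the reciprocity law. Section \ref{cheb} divides the characters into product sets on which Chebotarev's theorem can be used. Section \ref{first} finds the law of the first column of $\lambda$, and Section \ref{higher} treats the other columns. Section \ref{partitions} identifies the resulting measures and proves the main theorems. Section \ref{applications} gives applications.

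\section{Galois cohomology calculations} \label{cohom}

\subsection{Twists and their Selmer groups} \label{twists}

Throughout, $n\geq 3$ is a power of the prime $\ell$, and
\[ \zeta=e^{2\pi i/n},\qquad \OO=\Z_\ell[\zeta],\qquad \omega=\zeta-1,\qquad \ee(x)=e^{2\pi i x/\ell}. \]
Thus $\omega$ is a uniformizer of $\OO$, the residue field is $\F_\ell$, and $\omega^2$ divides $\ell$. A bar denotes the involution $\zeta\mapsto\zeta^{-1}$, and $\OO^+$ is its fixed ring. Note that $\bar\omega\equiv-\omega \pmod{\omega^2}$. Nonzero elements of $\OO^+$ have even valuation, and $\omega-\bar\omega$ has valuation $1$ if $\ell$ is odd and $2$ if $\ell=2$. Hence
\begin{equation} \label{skew}
\{x\in\omega\OO : \bar x=-x\}=(\omega-\bar\omega)\OO^+ .
\end{equation}

Let $G=\Gal(\overline{\Q}/\Q)$, with a fixed decomposition group $G_v$ at each place $v$. Let $E/\Q$ be an elliptic curve of discriminant $\Delta$, and put $T=E[\ell]$. \emph{We always assume that $G\to\mathrm{Aut}(T)$ is surjective.} The Weil pairing is written $x\wedge x'$. The set $S_0$ consists of $\infty$, $\ell$ and the primes of bad reduction.

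For $\chi:G\to\mu_n$, let $E^\chi=E\otimes\Z[\zeta](\chi)$ be the twist of $E$ in the sense of \cite{MRS}. It is an abelian variety with an action of $\Z[\zeta]$, and
\[ E^\chi[\ell^N]=E[\ell^N]\otimes\OO(\chi),\qquad E^\chi[\omega]\cong T. \]
Let $\Sel(\chi)$ be its $\ell^\infty$-Selmer group over $\Q$. As $T^G=0$, the subgroup $\Sel(\chi)[\omega^k]$ is the Selmer group of the isogeny $\omega^k$. Put
\[ \lambda_k'(\chi)=\dim_{\F_\ell}\Sel(\chi)[\omega^k]/\Sel(\chi)[\omega^{k-1}]. \]
If $\Sel(\chi)$ is finite, then $E^\chi$ has rank zero and
\[ \Sel(\chi)=\Sha(E^\chi)[\ell^\infty]\cong\bigoplus_i\OO/\omega^{\lambda_i}, \]
where $\lambda$ is the partition with columns $\lambda_k'(\chi)$. We then say that $\Sel(\chi)$ has \emph{type} $\lambda$.

Call a subgroup \emph{self-dual} if it equals its annihilator under the pairing at hand. The different of $\Z[\zeta]$ is principal, so the form $a\bar a'$ identifies $\Z[\zeta](\chi)$ with its $\Z$-dual and $E^\chi$ with its dual variety. By Tate local duality, the Kummer image $L_v^N(\chi)\subset H^1(G_v,E^\chi[\ell^N])$ is self-dual for the pairing induced by
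\begin{equation} \label{herm}
(x\otimes a,\;x'\otimes a')\longmapsto (x\wedge x')\otimes a\bar a'.
\end{equation}
The Kummer image $L_v(\chi)\subset H^1(G_v,T)$ for the isogeny $\omega$ is the preimage of $L_v^N(\chi)$ under the inclusion of $T$. It is also the image of $L_v^N(\chi)$ under the projection to $T$. These two maps are adjoint up to a unit. So $L_v(\chi)$ is self-dual for the symmetric $\F_\ell$-valued Tate pairing $\langle\ ,\ \rangle_v$. These groups depend only on $\chi|_{G_v}$.

We use Poitou--Tate duality \cite[Ch.~VIII]{NSW} in the following form. Let $\Sigma\supset S_0$ be finite, and let $U$ be a self-dual module of $\ell$-power order, unramified outside $\Sigma$. Then the classes of $H^1(G,U)$ unramified outside $\Sigma$ have self-dual image in $\bigoplus_{v\in\Sigma}H^1(G_v,U)$.

A prime $p\notin S_0$ is \emph{silent} if $\Frob_p$ has no eigenvalue $\pm1$ on $T$. At such a prime $H^i(G_p,T)=0$ for all $i$. The same then holds for every module whose composition factors are copies of $T$.

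A \emph{factor} is a pair $(p,\psi)$, where $p\notin S_0$ and $\psi$ is a Dirichlet character of conductor $p$ with $\psi^n=1$. If $\psi$ has order $n'$, it is the $n'$th power residue symbol of a unique prime of $\Q(\mu_{n'})$ above $p$. By the Frobenius of the factor we mean that of this prime. Put
\[ K_\Sigma=\Q\bigl(T,\ \mu_{2n},\ v^{1/n}\ :\ v\in\Sigma,\ v\neq\infty\bigr). \]
If $p\notin\Sigma$, then $n'$ and the Frobenius in $K_\Sigma$ determine $\psi|_{G_v}$ for all $v\in\Sigma$.

\begin{lemma} \label{onto}
Let $V\subset H^1(G,T)$ be a finite subgroup, and let $K\supset\Q(T)$ be a finite Galois extension of $\Q$. The evaluation map $G_K\to\Hom(V,T)$ is onto in each of the following cases.

{\rm (i)} $K=K'(T)$, where $K'/\Q$ has supersolvable Galois group. This includes $K=K_\Sigma$.

{\rm (ii)} $K$ is unramified outside $S_0$, and no nonzero class of $V$ is.
\end{lemma}

\begin{proof}
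The image is a $G$-submodule and $T$ is absolutely simple. So the image is $\Hom(V/V_0,T)$, where $V_0=V\cap H^1(\Gal(K/\Q),T)$. In case (ii) clearly $V_0=0$. For (i), note that $H^1(GL_2(\ell),T)=0$, since $GL_2(\ell)$ has a normal subgroup of order prime to $\ell$ without nonzero fixed vectors. Also $\Hom_G(\Gal(K/\Q(T)),T)=0$, since the $G$-chief factors of $\Gal(K/\Q(T))$ are cyclic. Inflation and restriction give $V_0=0$.
\end{proof}

\subsection{Heisenberg groups and quadratic forms}

Let $Y,Z$ be finite $\F_\ell[G]$-modules, and let $\beta:Y\times Y\to Z$ be symmetric, bilinear and equivariant. We define a central extension of groups with $G$-action
\[ 1\longrightarrow\mu_\ell\otimes Z\longrightarrow\He(\beta)\longrightarrow T\otimes Y\longrightarrow 1 \]
in which the commutator of $x\otimes y$ and $x'\otimes y'$ is $(x\wedge x')\otimes\beta(y,y')$. Its elements are pairs $(u,z)$ with $u\in T\otimes Y$, multiplied by the rule
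\[ (u,z)(u',z')=(u+u',\,z+z'+h(u,u')). \]
If $\ell$ is odd, $z$ ranges over $\mu_\ell\otimes Z$ and $h$ is half of the commutator pairing. If $\ell=2$, identify $T$ with $\F_4$, so that $G$ acts by semilinear maps. Put
\[ h(x\otimes y,\,x'\otimes y')=x\,x'^{\,2}\otimes\beta(y,y')\in\F_4\otimes Z, \]
and let $z$ range over the elements of $\F_4\otimes Z$ whose trace to $Z$ is $h(u,u)$. Here $G$ acts on the factor $\F_4$ of $\F_4\otimes Z$ through its field automorphisms. The construction is functorial in $(Y,Z,\beta)$, and it applies equally to $G_v$.

Let $\partial_\beta:H^1(T\otimes Y)\to H^2(\mu_\ell\otimes Z)$ be the connecting map. It is a quadratic map, whose polarization is the cup product for the commutator pairing. This is immediate for odd $\ell$, and is a result of Zarhin in general (see \cite[\S2]{PR}). Taking $Y=Z=\F_\ell$ and $\beta(y,y')=yy'$, we get quadratic forms
\[ \varphi_v=\inv_v\circ\,\partial_\beta:H^1(G_v,T)\longrightarrow\F_\ell \]
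with polarization $\langle\ ,\ \rangle_v$. They vanish on unramified classes for $v\notin S_0$, and $\sum_v\varphi_v$ vanishes on global classes. If $Z=\F_\ell$ and $G_v$ acts trivially on $Y$ and $Z$, then in any ordered basis of $Y$ functoriality gives
\begin{equation} \label{quad}
\inv_v\partial_\beta\Bigl(\sum_y w_y\otimes y\Bigr)=\sum_y\beta(y,y)\varphi_v(w_y)+\sum_{y<y'}\beta(y,y')\langle w_y,w_{y'}\rangle_v .
\end{equation}

A self-dual subspace is \emph{Lagrangian} if the quadratic form vanishes on it. For odd $\ell$ this is automatic. For $\ell=2$ the form is linear on a self-dual subspace, but it need not be zero.

\begin{lemma} \label{local}
Let $p\notin S_0$, and let $\chi:G_p\to\mu_n$ map inertia onto $\mu_n$. Define $a:G_p\to\F_\ell$ by $\chi\equiv1+a\omega\pmod{\omega^2}$. Then $L_p(\chi)=a\otimes T^{G_p}$, and the following hold.

{\rm (i)} If $\Frob_p=1$ on $T$, then the $\ell+1$ planes $b\otimes T$, for $0\neq b\in\Hom(G_p,\F_\ell)$, are pairwise complementary Lagrangians. Any other Lagrangian meets each of them in a line.

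{\rm (ii)} If $\Frob_p$ is a transvection and $\ell$ is odd, then $L_p(\chi)$ and the unramified subspace are the two Lagrangians of the plane $H^1(G_p,T)$.

{\rm (iii)} If $\Frob_p$ is a transvection and $\ell=2$, then $L_p(\chi)$ is not Lagrangian.
\end{lemma}

\begin{proof}
The inertia invariants of $E^\chi[\ell^\infty]$ are $E^\chi[\omega]$, so $E^\chi(\Q_p)/\omega=T^{G_p}$. The Kummer map is therefore the connecting map of $0\to T\to E^\chi[\omega^2]\to T\to0$. Since $E^\chi[\omega^2]\cong T\otimes\OO(\chi)/\omega^2$, it is $x\mapsto a\otimes x$. This class is ramified if $x\neq0$.

Note that $p\equiv1\pmod n$. If $\ell=2$, the preimage of a line of $T$ in the Heisenberg group is cyclic of order $4$. In (i), every $b$ then lifts to a character with values in $\Z/4$, so $\varphi_p(b\otimes x)=0$. For odd $\ell$ this follows from $x\wedge x=0$. The planes thus form one of the two rulings of a split quadric surface, which proves (i). Part (ii) is clear.

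In (iii), Frobenius inverts the cyclic group of order $4$ above the fixed line, while it acts on tame inertia as $p\equiv1\pmod 4$. Hence the ramified class $a\otimes x$ does not lift, and $\varphi_p(a\otimes x)\neq0$.
\end{proof}

\subsection{A skew-Hermitian presentation} \label{present}

Fix $N\geq1$, a finite set $S\supset S_0$, and a character $G_v\to\mu_n$ for each $v\in S$. These give groups $L_v^N$ and $L_v$. Let $V\subset H^1(G,T)$ consist of the classes which lie in $L_v$ for $v\in S$ and are unramified elsewhere, and let $v_1,\ldots,v_m$ be a basis of $V$. Fix a finite set $Q$ of primes outside $S$ such that
\begin{equation} \label{aux}
\text{each $q\in Q$ splits in $\Q(E[\ell^{N+1}])$, and $V$ injects into $\textstyle\bigoplus_{q\in Q}H^1(G_q,T)$.}
\end{equation}
Call $\chi:G\to\mu_n$ \emph{allowed} if it has the given restrictions at $S$, is trivial at $Q$, and ramifies outside $S$ only at silent primes. For such $\chi$ one has $\Sel(\chi)[\omega]=V$.

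The free $\Z/\ell^N$-module $\HH=\bigoplus_{q\in Q}H^1(G_q,E[\ell^N])$ carries a perfect symmetric pairing. Choose totally ramified characters $b_q:G_q\to\Z/\ell^N$. Then $b_q\cup b_q=0$, as $q\equiv1\pmod{\ell^{N+1}}$. So the unramified part of $\HH$ and $\bigoplus_q b_q\otimes E[\ell^N]$ are complementary and self-dual. Choose a basis $e_1,\ldots,e_s$ of the first, with $e_a$ reducing modulo $\ell$ to the localization of $v_a$ for $a\leq m$. Let $f_1,\ldots,f_s$ be the dual basis of the second, and put
\[ D=\langle f_1,\ldots,f_m,\ e_{m+1},\ldots,e_s\rangle . \]
This is self-dual. By Lemma \ref{local}(i), or rather its proof, $D/\ell$ is Lagrangian.

Let $\Gamma$ be a finite abelian $\ell$-group, and let $\Lambda$ be $(\OO/\ell^N)[\Gamma]$ or $(\OO/\omega)[\Gamma]$. Extend the involution to $\Lambda$ by inversion on $\Gamma$. Take an allowed $\chi$, and a homomorphism $\alpha:G\to\Gamma$ which is trivial at $S\cup Q$ and ramified only at silent primes. Take also a \emph{framing} $z\in(\mu_n\times\Gamma)^Q$. Let $U=E[\ell^N]\otimes\Lambda$, where $G$ acts on $\Lambda$ through $\chi\alpha$. For $v\in S$, let $L_v(U)$ be $L_v^N\otimes\Z[\Gamma]$ or $L_v\otimes\Z[\Gamma]$, according to the choice of $\Lambda$. For $w\in H^1(G,U)$ put
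\[ \loc w=(z_q\res_q w)_{q\in Q}\in\HH\otimes\Lambda . \]

\begin{lemma} \label{bij}
The maps $\res_v$ and $\loc$ send the classes of $H^1(G,U)$ unramified outside $S\cup Q$ bijectively onto
\[ \bigoplus_{v\in S}H^1(G_v,U)/L_v(U)\ \oplus\ (\HH/D)\otimes\Lambda . \]
\end{lemma}

\begin{proof}
The ring $\Lambda$ is local with socle $\F_\ell$, so (\ref{herm}) makes $U$ self-dual. The local conditions are self-dual, the framing preserves the pairing, and silent primes contribute nothing. By Poitou--Tate duality it is enough to prove injectivity.

First let $\Lambda=\F_\ell$, and let $w$ lie in the kernel. Reciprocity applied to $w$ and $v_a$ gives $\langle\loc w,e_a\rangle=0$ for $a\leq m$. Hence $\loc w\in\langle e_{m+1},\ldots,e_s\rangle$. Thus $w$ is unramified at $Q$, so $w\in V$. But $V$ maps isomorphically onto $\langle e_1,\ldots,e_m\rangle$, so $w=0$.

In general, a nonzero kernel contains a nonzero class killed by the maximal ideal of $\Lambda$. No subquotient of a power of $U$ has nonzero invariants, so this class comes from the socle $T$ of $U$. The framing acts trivially on the socle, and the local conditions pull back to those just considered. So the class is zero.
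\end{proof}

It follows that for each $a\leq m$ there is a unique class $w_a$, unramified outside $S\cup Q$ and lying in $L_v(U)$ for $v\in S$, with $\loc w_a\in e_a+D\otimes\Lambda$. Define an $m\times m$ matrix $M$ over $\Lambda$ by
\begin{equation} \label{defM}
\loc w_a\equiv e_a+\sum_{b\leq m}M_{ab}f_b \pmod{e_{m+1},\ldots,e_s}.
\end{equation}
We write $M^*$ for the conjugate transpose.

\begin{cor} \label{matrix}
One has $M^*=-M$. The classes $w_a$ and the matrix $M$ are compatible with reduction modulo $\omega$, and with the ring maps induced by homomorphisms $\Gamma\to\mu_n\times\Gamma'$. If $\Lambda=\OO/\ell^N$, then $M\equiv0\pmod\omega$ and the left kernel of $M$ is isomorphic to $\Sel(\chi)[\ell^N]$.
\end{cor}

\begin{proof}
Reciprocity applied to $w_a$ and $w_b$ gives $M_{ab}+\overline{M_{ba}}=0$. The compatibilities follow from uniqueness. If $\Lambda=\F_\ell$, then $w_a=v_a$ and $M=0$. Finally, the unramified part of $\HH$ lies in $\langle e_1,\ldots,e_m\rangle+D$. So every Selmer class is uniquely of the form $\sum x_aw_a$, and such a sum is a Selmer class exactly when $xM=0$.
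\end{proof}

We also need a correction to the forms $\varphi_v$. Suppose that $\ell=2$. For $v\in S$, the linear form $\varphi_v|_{L_v}$ is given by pairing with some element of $H^1(G_v,T)/L_v$. By Lemma \ref{bij} there is a class $\kappa\in H^1(G,T)$, unramified outside $S\cup Q$, which restricts to these elements and has $\loc\kappa\in D/\ell$. For odd $\ell$ put $\kappa=0$. In both cases let $\widetilde\varphi_v=\varphi_v+\langle\,\cdot\,,\kappa\rangle_v$. Then
\begin{equation} \label{kappa}
\widetilde\varphi_v(L_v)=0\quad(v\in S),\qquad \Bigl(\sum_{q\in Q}\widetilde\varphi_q\Bigr)(D/\ell)=0 .
\end{equation}
Moreover either $\kappa=0$ or $\kappa\notin V$.

\subsection{A reciprocity law} \label{recip}

Fix $k\geq2$ and take $N=k+1$. Let $\MM$ be the group of reductions modulo $\omega^k$ of the skew-Hermitian $m\times m$ matrices with entries in $\omega\OO$. The matrix of Corollary \ref{matrix} over $\OO/\ell^N$ reduces to an element of $\MM$. Indeed, if $x$ lifts a diagonal entry, then $x-(x+\bar x)/2$ is skew and is congruent to $x$ modulo $\ell^k$.

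A \emph{framed factor} is a triple $\xi=(p,\psi,z)$, where $(p,\psi)$ is a factor of order $n$, the prime $p\notin S$ is silent, and $z\in\mu_n^Q$. Fix $\chi_0:G\to\mu_n$ unramified outside $S$. A \emph{box} is a product $\Xi_1\times\cdots\times\Xi_k$ of finite sets of framed factors with three properties:
\begin{enumerate}
\item each $\Xi_i$ contains all the framings of its factors;
\item the restriction of $\psi$ to $G_v$ is constant on $\Xi_i$, for every $v\in S\cup Q$;
\item the characters $\chi_0\psi_1\cdots\psi_k$ are allowed.
\end{enumerate}
Let $M(\xi_1,\ldots,\xi_k)\in\MM$ be the matrix of $\chi_0\psi_1\cdots\psi_k$ with framing $z_1\cdots z_k$.

Let $\MM_j\subset\MM$ consist of the matrices $X-X^*$ for which $X$ has entries in $\omega^j\OO$. By (\ref{skew}), $\MM_1=\MM$. Let $\theta$ be a non-trivial character of $\MM$, and let $j<k$ be the largest index such that $\theta$ is non-trivial on $\MM_j$. Given a point $(\xi_1,\ldots,\xi_k)$ of the box and elements $\xi_i'\in\Xi_i$ for $i\leq j$, put
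\[ \nabla M=\sum_{I\subset\{1,\ldots,j\}}(-1)^{j-|I|}M(\xi^I), \]
where $\xi^I$ is obtained by replacing $\xi_i$ with $\xi_i'$ for $i\in I$.

\begin{prop} \label{law}
Fix $\xi_1,\ldots,\xi_k,\xi_1',\ldots,\xi_{j-1}'$ with distinct primes, and let $\Sigma$ consist of these primes and $S\cup Q$. Let $\xi_j'=(p,\psi,z)$ vary in $\Xi_j$, with $p\notin\Sigma$. Then one of the following holds.

{\rm (i)} For every $(p,\psi)$, the average of $\theta(\nabla M)$ over $z$ is zero.

{\rm (ii)} There is a Galois extension $K/\Q$, unramified outside $\Sigma$ and of degree bounded in terms of $n,m,k$, such that
\[ \theta(\nabla M)=\nu(g)\,F(g|_{K_\Sigma}) \]
for any Frobenius element $g\in\Gal(KK_\Sigma/\Q(\zeta))$ of $(p,\psi)$. Here $F$ and $\nu$ are functions of absolute value $1$, with $\nu$ defined on the elements having no eigenvalue $1$ on $T$. Moreover there are $\sigma\in\Gal(KK_\Sigma/K_\Sigma)$ and $1\neq c\in\mu_\ell$ such that $\nu(\sigma g)=c\,\nu(g)$ for all $g$.
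\end{prop}

\begin{proof}
Steps 1)--3) apply to arbitrary $\xi_j,\xi_j'\in\Xi_j$.

1) We first express $\theta(\nabla M)$ by data modulo $\omega$. By the choice of $j$, there is a nonzero matrix $(c_{ab})$ over $\F_\ell$ such that
\[ \theta\bigl(\omega^jX-(\omega^jX)^*\bigr)=\ee\Bigl(\sum_{a,b} c_{ab}X_{ab}\Bigr) \]
for all $X$ over $\OO$. Replacing $\omega^jX$ by its conjugate transpose shows that $c_{ba}=(-1)^{j+1}c_{ab}$.

Let $\Gamma=(\Z/n)^j$, written additively. Define $\alpha:G\to\Gamma$ and $\gamma_q\in\Gamma$ by
\[ \psi_i'/\psi_i=\zeta^{\alpha_i},\qquad z_{i,q}'/z_{i,q}=\zeta^{\gamma_{q,i}}. \]
Form the matrix over $(\OO/\ell^N)[\Gamma]$ for $\chi_0\psi_1\cdots\psi_k$ and $\alpha$, with framing $(z_1\cdots z_k,\gamma)$. Write its entries as $\sum_{g\in\Gamma}M_{ab}(g)[g]$. By Corollary \ref{matrix}, $M_{ba}(-g)=-\overline{M_{ab}(g)}$, and $M(\xi^I)$ is the image of this matrix under $[g]\mapsto\prod_{i\in I}\zeta^{g_i}$. Therefore
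\[ (\nabla M)_{ab}=\sum_gM_{ab}(g)\prod_{i\leq j}(\zeta^{g_i}-1). \]

Group the triples $(a,b,g)$ into orbits under $(a,b,g)\mapsto(b,a,-g)$. An orbit of size two contributes a matrix $X-X^*$ in $\MM_j$, on which $\theta$ equals $\ee(c_{ab}\,g_1\cdots g_jM_{ab}(g))$. A fixed triple contributes nothing, unless $\ell=2$ and $g=(n/2,\ldots,n/2)$. In that case it contributes the skew diagonal entry $(-2)^jM_{aa}(g)$, of valuation at least $jn/2$. If $(j,n)\neq(1,4)$, this valuation is at least $j+2$, and the term lies in $\MM_{j+1}$ by (\ref{skew}). If $(j,n)=(1,4)$, the entry is $(\omega-\bar\omega)\zeta M_{aa}(g)$ with $\zeta M_{aa}(g)\in\OO^+$, and $\theta$ takes the value $\ee(c_{aa}M_{aa}(g))$ on it.

Put $B_{ab}(g)=c_{ab}\,g_1\cdots g_j$ on one triple from each orbit of size two. Put $B_{aa}(2)=c_{aa}$ if $(j,n)=(1,4)$, and put $B_{ab}(g)=0$ in all other cases. Then
\begin{equation} \label{Psi}
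\theta(\nabla M)=\ee(\Psi),\qquad \Psi=\sum_{a,b,g}B_{ab}(g)M_{ab}(g)\bmod\omega .
\end{equation}
Since $g_1\cdots g_j=0$ in $\F_\ell$ at the fixed triples, we also have
\begin{equation} \label{B}
B_{ab}(g)-B_{ba}(-g)=c_{ab}\,g_1\cdots g_j,\qquad B_{aa}(0)=0 .
\end{equation}

2) From now on we work modulo $\omega$. Let $Y$ be the $\F_\ell$-space with basis the pairs $(a,g)$, for $a\leq m$ and $g\in\Gamma$, together with one more vector $y_0$. The group $\Gamma$ translates $g$ and fixes $y_0$. Let $Z=\F_\ell[t]/(t^2)$, on which $g$ acts as $1+g_jt$. Let $G$ act on $Y$ and $Z$ through $\alpha$. Define $\beta=\beta_0+t\beta_1$ by
\begin{align*}
\beta_0((a,g),(b,h))&=c_{ab}\prod_{i<j}(g_i-h_i),\\
\beta_1((a,g),(b,h))&=B_{ab}(g-h)+h_j\,\beta_0((a,g),(b,h)),
\end{align*}
together with $\beta(y_0,y_0)=0$ and $\beta(y,y_0)=\beta(y_0,y)=\beta(y,y)$ for $y=(a,g)$. Then $\beta$ is $\Gamma$-equivariant, and it is symmetric by (\ref{B}). The classes $w_1,\ldots,w_m$ over $\F_\ell[\Gamma]$ and the class $\kappa\otimes y_0$ together form a class $w\in H^1(G,T\otimes Y)$.

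Forgetting $g_j$ gives quotients $\Gamma'$ of $\Gamma$ and $Y'$ of $Y$. The form $\beta_0$ descends to a nonzero form $\beta'$ on $Y'$. By Corollary \ref{matrix}, the image $w'\in H^1(G,T\otimes Y')$ of $w$ does not depend on $\xi_j$ or $\xi_j'$.

3) For $v\in S\cup Q$ the group $G_v$ acts trivially on $Y$ and $Z$, so we may put $I_v(\beta_i)=\inv_v\partial_{\beta_i}(\res_v w)$ for $i=0,1$. We compute these by (\ref{quad}). The effect of the terms involving $y_0$ is to replace $\varphi_v$ by $\widetilde\varphi_v$. For $v\in S$ all of the remaining components of $\res_vw$ lie in $L_v$. So (\ref{kappa}) gives
\begin{equation} \label{atS}
I_v(\beta_0)=I_v(\beta_1)=0\qquad(v\in S).
\end{equation}

Put $\iota_q=I_q(\beta_0)$, which depends only on $w'$. By (\ref{defM}), the component of $(\gamma_q\res_qw)_q$ at $y=(a,g)$ is
\[ w_y\equiv\delta_{g,0}\,e_a+\sum_bM_{ab}(g)f_b\pmod{e_{m+1},\ldots,e_s}. \]
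Apply (\ref{quad}) to these components and $\beta_1$, and sum over $Q$. The quadratic terms vanish: by (\ref{kappa}) if $g\neq0$, and because $B_{aa}(0)=0$ if $g=0$. Also
\[ \langle w_{(a,g)},w_{(b,h)}\rangle=\delta_{h,0}M_{ab}(g)+\delta_{g,0}M_{ba}(h), \]
and $\beta_1((a,g),(b,0))=B_{ab}(g)$. So the bilinear terms add up to $\Psi$. The pullback of $\beta_1$ by $\gamma_q$ is $\beta_1+\gamma_{q,j}\beta_0$, and we obtain
\begin{equation} \label{atQ}
\Psi=\sum_{q\in Q}I_q(\beta_1)+\sum_{q\in Q}\gamma_{q,j}\,\iota_q .
\end{equation}

4) Suppose that some $\iota_q$ is nonzero. Apply the above to two framings of one factor $(p,\psi)$, in the roles of $\xi_j$ and $\xi_j'$. Then $\alpha_j=0$, so $\beta_1$ is $G$-invariant and $\partial_{\beta_1}(w)$ is a global class. Its invariants outside $S\cup Q$ vanish, since $w$ is locally trivial at silent primes and everything is unramified at the other primes. By reciprocity and (\ref{atS}), $\sum_qI_q(\beta_1)=0$. Hence a change in the framing of $(p,\psi)$ multiplies $\theta(\nabla M)$ by $\ee(\sum_q\gamma_{q,j}\iota_q)$, and (i) holds.

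5) Suppose now that all $\iota_q$ vanish. Let $G_\Sigma$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma$. The class $\partial_{\beta'}(w')\in H^2(G_\Sigma,\mu_\ell)$ is everywhere locally trivial. It is therefore zero, because $\Z$ has class number one. Choose a cocycle $\widetilde w':G_\Sigma\to\He(\beta')$ lifting $w'$. This choice is made independently of $\xi_j'$.

The group $\He(\beta_0)$ is the fibre product of $\He(\beta')$ and $T\otimes Y$ over $T\otimes Y'$. So $\widetilde w'$ and a suitable cocycle for $w$ define a cocycle $\widetilde w:G\to\He(\beta_0)$. Let $o\in H^2(G,\mu_\ell)$ be the obstruction to lifting it through the central extension
\[ 1\longrightarrow\mu_\ell\otimes tZ\longrightarrow\He(\beta)\longrightarrow\He(\beta_0)\longrightarrow1 . \]
For $v\in S\cup Q$ this extension is, over $G_v$, the pullback of $\He(\beta_1)$. Hence $\inv_vo=I_v(\beta_1)$.

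If $v\notin S$ is silent, then $T\otimes Y$ and $T\otimes Y'$ have no $G_v$-cohomology. So $\res_v\widetilde w$ comes from a class $\nu_v\in H^1(G_v,\mu_\ell)$, and $\nu_v$ is the unique class mapping to $\res_v\widetilde w'$. The obstruction to lifting $\nu_v$ to $\mu_\ell\otimes Z$ is $\alpha_j\cup\nu_v$. At all other primes $o$ is unramified, as it is at silent primes outside $\Sigma\cup\{p\}$. Reciprocity, (\ref{atS}) and (\ref{atQ}) now give
\[ \Psi=-\inv_p(\alpha_j\cup\nu_p)-\sum_{v\in\Sigma\setminus(S\cup Q)}\inv_v(\alpha_j\cup\nu_v). \]
The last sum depends on $\xi_j'$ only through the restrictions of $\psi$ at $\Sigma$. It gives the function $F$.

Let $K_1$ be the compositum of $\Q(T,\zeta)$ and the field cut out by $\alpha_1,\ldots,\alpha_{j-1}$. The cocycle $\widetilde w'$ is a homomorphism on $G_{K_1}$. Let $K$ be the fixed field of its kernel. Suppose that $g$ fixes $\zeta$ and has no eigenvalue $1$ on $T$. Then $g-1$ is invertible on $T\otimes Y'$. So there is a unique $\nu(g)\in\mu_\ell$ of the form $u^{-1}\widetilde w'(g)\,g(u)$ with $u\in\He(\beta')$.

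The class $\nu_p$ is unramified, and its value at a Frobenius element $g$ of $(p,\psi)$ is $\nu(g)$. It is thus the Kummer class of a $p$-adic unit $x$ with $\psi(x)^{n/\ell}=\nu(g)$. On inertia at $p$ we have $\zeta^{\alpha_j}=\psi$. Local class field theory gives
\[ \ee\bigl(\inv_p(\alpha_j\cup\nu_p)\bigr)=\nu(g)^{\pm1}, \]
with a sign that depends only on conventions. This proves the formula in (ii), after inverting $\nu$ if necessary.

6) It remains to find $\sigma$. Omit $y_0$ from $Y'$ if $\kappa=0$. The group $J=w'(G_{K_1})$ is a $G$-submodule of $T\otimes Y'$. Inertia at $p_i'$ acts trivially on $T$ and maps onto the $i$th factor of $\Gamma'$, so $J$ is stable under $\Gamma'$. In the $\Gamma'$-coinvariants, $w'$ becomes the tuple $v_1,\ldots,v_m$, followed by $\kappa$ if $\kappa\neq0$. These classes are independent, so $J$ maps onto the coinvariants by Lemma \ref{onto}(i). By Nakayama's lemma, $J=T\otimes Y'$.

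Since $\beta'\neq0$, some commutator $\sigma$ of two elements of $G_{K_1}$ has $1\neq\widetilde w'(\sigma)\in\mu_\ell$. It acts trivially on $K_\Sigma$, which is abelian over $\Q(T,\zeta)$. By the definition in step 5), $\nu(\sigma g)=\widetilde w'(\sigma)\nu(g)$.
\end{proof}

\section{Chebotarev's theorem for a random conductor} \label{cheb}

A primitive Dirichlet character $\chi$ with $\chi^n=1$ is the product of its factors and of one of the finitely many such characters unramified outside $S_0$. We distinguish three \emph{kinds} of factors of order $n$. Such a factor is \emph{split} if $\Frob_p=1$ on $T$. It is \emph{silent} if $p$ is silent. It is \emph{parabolic} if $\Frob_p$ or $-\Frob_p$ is a transvection. The \emph{class} of a factor records its order, its kind (if any), and its restrictions to $G_v$ for $v\in S_0$. Given the order, the class is determined by the Frobenius in $K_{S_0}$.

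We consider two families of primitive characters.
\begin{enumerate}
\item $\XX_1$ consists of all $\chi$ with $\chi^n=1$. If $\ell=2$, we assume when treating $\XX_1$ that $\Delta$ is not a square in $\Q(\zeta)$. All three kinds then have positive density.
\item $\XX_2$, defined for $\ell=2$, consists of the products of factors $(p,\psi)$ of order $n$ with $p$ split in $\Q(\sqrt\Delta)$. These factors are exactly the split and the silent ones, and both kinds have positive density.
\end{enumerate}
Let $\XX$ be either family, and let $\XX(H)$ be its set of members of conductor at most $H$. Fix $0<\eta<1/2$, and put
\[ \LL=\log H,\qquad y=\exp(\LL^\eta),\qquad \epsilon=\LL^{-2}. \]
Divide $(y,\infty)$ into the intervals $(y(1+\epsilon)^i,\,y(1+\epsilon)^{i+1}]$. A \emph{cell} is a set
\[ \{\chi_s\psi_1\cdots\psi_r\ :\ (p_i,\psi_i)\in P_i\}, \]
where $\chi_s$ is ramified only at primes up to $y$, and $P_i$ is the set of all factors of a given class with $p$ in a given interval. The $r$ intervals are required to be distinct. For a uniformly chosen element of a cell, the $r$ factors are independent.

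Fix constants $d$ and $A$. Call a finite set $\Sigma$ of primes \emph{regular} if it has the following property. Let $K/\Q$ be Galois, unramified outside $\Sigma\cup S_0$ and of degree at most $\LL^A$. Suppose that $\Gal(K/\Q)$ has an abelian normal subgroup of exponent dividing $n$ and index at most $d$. Let $x\geq y$ and $x'\geq(1+\epsilon)x$. Choose uniformly a prime in $(x,x']$ outside $\Sigma$, and then a prime of $K$ above it. Then its Frobenius element is within $\LL^{-A}$ of uniform, in total variation.

We need the following result, which is Theorem 1.9 of \cite{LOS} for the base field $\Q$, slightly weakened.

\begin{theorem} \label{los} {\rm (Lemke Oliver and Smith)}
Fix $d'\geq2$ and $0<\varepsilon<1$. There is $c>0$ such that, among the non-trivial Galois extensions $K/\Q$ with degree at most $d'$ and absolute discriminant $\Delta_K\leq X$, all but $O_{d',\varepsilon}(X^{2\varepsilon})$ satisfy
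\[ \Bigl|\sum_{p\leq x}\rho(\Frob_p)\Bigr|\leq \frac{x}{\log x}\exp\bigl(-c\sqrt{\log x}\bigr) \]
for every faithful irreducible character $\rho$ of $\Gal(K/\Q)$ and every $x\geq(\log\Delta_K)^{2+d'/(2\varepsilon)}$. The sum is over unramified primes.
\end{theorem}

\begin{prop} \label{cells}
There are $c_0,C_0>0$, depending only on $E$ and $\XX$, with the following property. Fix $\eta,d,A,t$. As $H\to\infty$, all but a proportion $o(1)$ of $\XX(H)$ is a disjoint union of cells satisfying {\rm (i)} and {\rm (ii)}.

{\rm (i)} The character $\chi_s$ has at most $C_0\eta\log\LL$ factors, and $r\leq C_0\log\LL$. Each kind of factor occurring in $\XX$ occurs for at least $c_0\log\LL$ of the indices $i$.

{\rm (ii)} Choose $\chi$ uniformly from the cell. Choose independently at most $t$ further primes, each uniformly from some $P_i$ or from $(H,2H]$. These primes and the primes of $\chi$ form a regular set with probability at least $1-\LL^{-A}$.
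\end{prop}

\begin{proof}
1) The number of members of $\XX$ of conductor $f$ is a multiplicative function of $f$. Its values at primes are bounded, are determined by a Frobenius class, and have a mean $\mu>0$. Hence $|\XX(H)|\sim cH\LL^{\mu-1}$ for some $c>0$, by Wirsing's theorem. If $g$ is squarefree and prime to $S_0$, and $f_\chi$ is the conductor of a random $\chi$, it follows that
\begin{equation} \label{div}
\Prob(g\mid f_\chi)\ll\LL\,\tau_n(g)/g,
\end{equation}
where $\tau_n$ is the $n$-fold divisor function. So the probability that two primes of $f_\chi$ lie in the same interval is $O(\LL\epsilon\log\LL)=o(1)$.

The bounds in (i) hold for almost all $\chi$ by the usual Hardy--Ramanujan argument. Namely, give each factor being counted a fixed weight, apply the estimate
\[ \sum_{f\leq H}h(f)\ll H\LL^{-1}\exp\Bigl(\sum_{p\leq H}h(p)/p\Bigr) \]
of \cite[Ch.~III.3]{Te} to the resulting multiplicative function $h$, and use Markov's inequality. The conductors in a cell satisfying (i) differ by a factor $1+o(1)$. So the cells which are only partly contained in $\XX(H)$ are negligible.

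2) Put $d'=dn^d$ and $\varepsilon=1/(8d')$. To each exceptional field of Theorem \ref{los} attach the product $f$ of its ramified primes outside $S_0$, and let $\mathcal B$ be the set of these $f$. Since $\Delta_K\ll f^{d'}$, the set $\mathcal B$ has $O(X^{1/4})$ elements up to $X$. Fix a large constant $A_1$, and let $\mathcal B'=\{f\in\mathcal B:f>\LL^{A_1}\}$.

We claim that, for large $H$, a set $\Sigma$ is regular if its product is at most $\exp(\LL^2)$ and has no divisor in $\mathcal B'$. Let $K$ be as in the definition, and let $\rho\neq1$ be an irreducible character of $\Gal(K/\Q)$. Then $\rho(1)\leq d$, so $\rho$ cuts out a field $K'$ of degree at most $d'$. For each fixed $A_2$ we have
\[ \Bigl|\sum_{p\leq x}\rho(\Frob_p)\Bigr|\ll x(\log x)^{-A_2}\qquad(x\geq y). \]
If $K'$ is not exceptional, this is Theorem \ref{los}. If it is exceptional, then $\Delta_{K'}\leq\LL^{O(1)}\leq(\log x)^{O(1)}$. The bound is then the Siegel--Walfisz form of Chebotarev's theorem, which follows from \cite{LO} and the theorems of Stark \cite{St} and Siegel on the exceptional zero. The interval $(x,x']$ contains $\gg\epsilon x'/\log x'$ primes. Fourier inversion on $\Gal(K/\Q)$, with $A_2$ large, proves the claim.

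3) Put $W(\chi)=\sum_{f\in\mathcal B'}\gcd(f,f_\chi)/f$. By (\ref{div}) its mean over $\XX(H)$ is
\[ \ll\LL\sum_{f\in\mathcal B'}\tau_{n+1}(f)/f\ll\LL^{1-A_1/4}. \]
We discard the cells on which its mean exceeds $\LL^{2-A_1/4}$. Each of the further primes in (ii) takes a given value $p$ with probability $O(\LL^3/p)$. So, given $\chi$, some $f\in\mathcal B'$ divides the product of all the primes with probability $O(\LL^{3t}W(\chi))$. Taking $A_1$ large proves (ii).
\end{proof}

In the next two sections a cell means one given by Proposition \ref{cells}. We fix $\eta<c_0/(2C_0)$ and take $d,t$, and then $A$, sufficiently large. All estimates $o(1)$ are uniform in the cell. Note that a subset of a regular set is regular.

\section{The first column} \label{first}

Put $(r)=\prod_{i=1}^r(1-\ell^{-i})$ and $c_\ell=\prod_{i\geq1}(1-\ell^{1-2i})$, and define
\[ \pi(r)=\frac{c_\ell\,\ell^{-r(r-1)/2}}{(r)},\qquad \pi_{Sp}(r)=\ell^{-r}\pi(r). \]
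The measure $\pi$ is the limiting corank law for alternating matrices, and has total mass one on each parity class. With $\pi_{Sp}(-1)=0$, one checks that
\begin{equation} \label{sum}
\pi_{Sp}(r)+\pi_{Sp}(r-1)=\pi(r).
\end{equation}

When $\ell=2$, we call $E$ \emph{orthogonal} if $\varphi_v$ vanishes on the Kummer image of $E(\Q_v)/2E(\Q_v)$ for all $v\in S_0$. The Markov chain in the next proof is that of Klagsbrun, Mazur and Rubin \cite{KMR}.

\begin{prop} \label{col1}
Let $\chi$ be uniform in a cell. With probability $1-o(1)$, no nonzero class of $\Sel(\chi)[\omega]$ is unramified outside $S_0$. The law of $\lambda_1'(\chi)$ has the following limit.

{\rm (i)} For $\XX_1$ it is $\pi/2$ if $\ell$ is odd, and $\pi_{Sp}$ if $\ell=2$.

{\rm (ii)} For $\XX_2$, suppose that the characters of the cell are trivial at $S_0$. If $E$ is orthogonal, the limit is the restriction of $\pi$ to the integers of the same parity as $\dim\Sel_2(E/\Q)$. Otherwise it is $\pi_{Sp}$.
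\end{prop}

\begin{proof}
1) Only finitely many classes are unramified outside $S_0$. By Lemma \ref{onto}(i), a nonzero one is locally trivial at a split factor with probability $\ell^{-2}+o(1)$, independently for each split index. If it is not locally trivial there, it is not a Selmer class, by Lemma \ref{local}(i). This proves the first assertion.

2) Set aside one silent index $i_0$, and let $\Sigma$ be the set of primes of the other factors of $\chi$. By ramification, $\Gal(K_{S_0\cup\Sigma}/K_{S_0})\cong\mu_n^\Sigma$. So if $\Sigma$ is regular, the values $\psi_{i_0}(p)$ for $p\in\Sigma$ are jointly within $o(1)$ of uniform. We may therefore work in the following model. At the prime of a factor $(p,\psi)$, the local character is $\psi|_{G_p}$ times an unramified character $u_p$. The $u_p$ are uniform, and independent of each other and of the factors. The local characters at $S_0$ are constant on the cell.

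Start with the Selmer group for $T$ which has the conditions $L_v$ at $S_0$ and at the primes of $\chi_s$, and is unramified elsewhere. Its dimension is at most $2C_0\eta\log\LL+O(1)$. Now reveal the remaining factors one at a time, each time replacing the unramified subspace $H^1_\ur$ at $p$ by $L_p$. We abandon the process if the revealed primes cease to be regular, which happens with probability $o(1)$.

Let $V$ and $V'$ be the groups before and after one step. Let $W\subset H^1(G_p,T)$ be the image of the Selmer group with no condition at $p$. It is self-dual by Poitou--Tate duality, it does not depend on $u_p$, and $W\cap H^1_\ur=\res_pV$. Moreover
\begin{equation} \label{step}
\dim V'-\dim V=\dim(W\cap L_p)-\dim(W\cap H^1_\ur).
\end{equation}
Apply Lemma \ref{onto}(i) and regularity to the field cut out by $V$ over $K_{S_0}$. It follows that, given the past, $\res_p:V\to H^1_\ur=T/(\Frob_p-1)T$ is a uniformly chosen linear map, up to an error $O(\LL^{-A})$. Since $|V|\leq\LL^{O(1)}$ throughout, these errors are negligible below.

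3) The map $\res_p$ fails to be onto with probability $O(1/|V|)$, and always $|V'|\leq\ell^2|V|$. If it is onto, then $W=H^1_\ur$. In that case $|V'|\leq|V|$, and $|V'|=\ell^{-2}|V|$ for a split factor. So the conditional mean of $|V'|$ is at most $|V|+O(1)$ in general, and at most $\ell^{-2}|V|+O(1)$ at a split step.

Fix a large integer $b$. Reserve $b$ split indices for the end. For $\XX_1$, place one parabolic index just before them. Order the other indices so that split ones occur with bounded gaps, as Proposition \ref{cells}(i) allows. By the choice of $\eta$, the mean of $|V|$ just before the last $b$ steps is then bounded independently of $b$, for large $H$.

4) Suppose that the conditions imposed before the last $b$ steps are Lagrangian. By reciprocity $W$ is then Lagrangian at each of these steps, and Lemma \ref{local}(i) evaluates (\ref{step}). If $\res_p$ has rank two, the dimension falls by two. If it has rank one, the dimension is unchanged. If it has rank zero, then $W$ is one of the $\ell$ ramified planes of that lemma, and $L_p$ is uniform among them. The dimension then rises by two with probability $1/\ell$, and is otherwise unchanged.

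This is the square of the chain which moves from $r$ to $r+1$ with probability $\ell^{-r}$, and to $r-1$ otherwise. That chain is irreducible, has period two, and is reversible with respect to $\pi$. By step 3), on letting $H\to\infty$ and then $b\to\infty$, the final dimension has law $\pi$ on the parity class in which these $b$ steps start.

If $\ell$ is odd, $-1$ is a commutator in $SL_2(\ell)$. So some element of $\Gal(K_{S_0}/\Q(\zeta))$ acts as $-1$ on $T$ and fixes all the radicals. Hence the parabolic factor has a transvection as its Frobenius with probability $1/2+o(1)$, independently of the past. In that case the parity changes, by Lemma \ref{local}(ii) and (\ref{step}). In the other case $H^1(G_p,T)=0$ and nothing changes. This proves (i) for odd $\ell$.

In (ii) with $E$ orthogonal, all the conditions are Lagrangian, and every factor is split or silent. Imposing such factors one at a time, starting from $\Sel_2(E/\Q)$, never changes the parity. This proves the orthogonal case.

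5) In the remaining cases $\ell=2$, and the sum $L$ of the local conditions imposed before the last $b$ steps is not Lagrangian. For $\XX_1$ this follows from Lemma \ref{local}(iii). Let $L_0$ be the kernel of the linear form $\sum_v\varphi_v$ on $L$. At any later stage, the Selmer group with condition $L_0^\perp$ maps onto a singular line in the quadratic plane $L_0^\perp/L_0$. This plane is thus hyperbolic. Its three lines are $L/L_0$ and two singular lines $L^\pm/L_0$.

Let $r,r^+,r^-$ be the dimensions of the Selmer groups with conditions $L,L^+,L^-$. It follows that $\{r^+,r^-\}=\{r,r+1\}$. The spaces $L^\pm$ are Lagrangian. Steps 2) and 4) did not use that the condition already imposed is a direct sum of local ones, so they apply to $r^+$ and to $r^-$. Since these have opposite parities,
\[ \Prob(r=i)+\Prob(r=i-1)=\Prob(r^+=i)+\Prob(r^-=i)\longrightarrow\pi(i). \]
By (\ref{sum}) and induction on $i$, the limiting law of $r$ is $\pi_{Sp}$.
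\end{proof}

\section{The remaining columns} \label{higher}

For $M\in\MM$, define $\lambda_1'(M),\ldots,\lambda_k'(M)$ from the left kernel of $M$ on $(\OO/\omega^k)^m$, in the same way as for $\Sel(\chi)$.

\begin{prop} \label{col2}
Fix $k\geq2$ and integers $m=r_1\geq r_2\geq\cdots\geq r_k\geq0$. Let $\chi$ be uniform in a cell, and let $M$ be uniform in $\MM$. Then
\begin{align*}
&\Prob\bigl(\lambda_i'(\chi)=r_i\text{ for }i\leq k\bigr)\\
&\qquad=\Prob\bigl(\lambda_1'(\chi)=m\bigr)\,\Prob\bigl(\lambda_i'(M)=r_i\text{ for }i\leq k\bigr)+o(1).
\end{align*}
\end{prop}

\begin{proof}
1) We may assume that $m\geq1$ and that the indices $1,\ldots,k$ are silent. Write $\chi=\chi_0\psi_1\cdots\psi_k$, and let $S$ consist of $S_0$ and the primes of $\chi_0$. Put $V=\Sel(\chi)[\omega]$. Choose a list $Q$ of $m$ primes, independently and uniformly from $(H,2H]$. Choose also independent uniform framings $z_1,\ldots,z_k\in\mu_n^Q$.

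Let $\mathcal A$ be the event that all of the following hold: $\dim V=m$; no nonzero class of $V$ is unramified outside $S_0$; the primes of $Q$ are distinct and satisfy (\ref{aux}); and $\chi$ is trivial at $Q$.

Suppose that $\chi$ satisfies the first two conditions and that its primes are regular. By Lemma \ref{onto}(ii), the field cut out by $V$ over $\Q(E[\ell^{N+1}])$ has Galois group $\Hom(V,T)$. This field is unramified at $p_1$, where the field of $\chi$ is totally ramified. Hence $\Prob(\mathcal A\mid\chi)=\delta+o(1)$, with $\delta>0$ depending only on $E,n,m,k$. By the first assertion of Proposition \ref{col1}, for every bounded function $f$,
\begin{equation} \label{switch}
\mathbb E\bigl[1_{\mathcal A}f(\chi)\bigr]=\delta\,\mathbb E\bigl[1_{\lambda_1'(\chi)=m}f(\chi)\bigr]+o(1).
\end{equation}

2) Condition on $\chi_0$, on $Q$, and on the restrictions of $\psi_1,\ldots,\psi_k$ at $S\cup Q$. These data determine whether $\mathcal A$ holds. When it does, $(\xi_1,\ldots,\xi_k)$ is uniform in a box $\Xi$, on which we define $M$ as in Subsection \ref{recip}. We claim that for each non-trivial character $\theta$ of $\MM$,
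\begin{equation} \label{weyl}
\mathbb E\bigl[1_{\mathcal A}\,|\mathbb E_\Xi\,\theta(M)|\bigr]=o(1).
\end{equation}
Given this, Fourier inversion shows that $M$ is asymptotically uniform on $\mathcal A$. The proposition then follows from Corollary \ref{matrix} and (\ref{switch}).

3) Let $j$ be the index attached to $\theta$. Applying the Cauchy--Schwarz inequality once in each of the first $j$ variables gives
\[ |\mathbb E_\Xi\,\theta(M)|^{2^j}\leq\mathbb E\,\theta(\nabla M), \]
where all the $\xi_i$ and $\xi_i'$ are independent and uniform in $\Xi_i$.

A character has at most $n^{|S\cup Q|}\leq\LL^{C_1-1}$ possible restrictions at $S\cup Q$, with $C_1$ independent of $A$. So outside an event of probability $O(1/\LL)$, every $\Xi_i$ has relative size at least $\LL^{-C_1}$ in $P_i\times\mu_n^Q$. We keep only such boxes. The law of $(\chi,Q,\psi_1',\ldots,\psi_{j-1}')$ then has density at most $\LL^{kC_1}$ with respect to independent uniform choices. By Proposition \ref{cells}(ii), apart from an event of probability $o(1)$, the primes fixed in Proposition \ref{law} are distinct and the primes of its set $\Sigma$ form a regular set.

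Fix such a choice and average over $\xi_j'$. The event $p_j'\in\Sigma$ is negligible. In case (i) of Proposition \ref{law} the remaining average is zero. In case (ii), the field $KK_\Sigma$ has degree $\LL^{O(1)}$, and it is abelian of exponent dividing $n$ over the field $K(T,\mu_{2n})$ of bounded degree. So regularity applies to it. The factors of $\Xi_j$ are defined by an interval and a condition on the Frobenius in $K_\Sigma$. Hence, up to an error $O(\LL^{C_1-A})$, their Frobenius in $KK_\Sigma$ is uniform on a union of cosets of $\Gal(KK_\Sigma/K_\Sigma)$. Multiplication by $\sigma$ preserves this set and multiplies $\nu F$ by $c\neq1$. So the average is $o(1)$, and (\ref{weyl}) follows.
\end{proof}

\section{Random partitions} \label{partitions}

\subsection{The measures}

For a partition $\lambda$, write $|\lambda|$ for its size, $l(\lambda)$ for its number of parts, $o(\lambda)$ for its number of odd parts, and $m_i(\lambda)=\lambda_i'-\lambda_{i+1}'$ for the multiplicity of $i$. Put
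\[ [r]=\prod_{1\leq i\leq r/2}(1-\ell^{-2i}),\qquad
\mathrm{wt}(\lambda)=\frac{c_\ell}{\ell^{\sum_i\binom{\lambda_i'}{2}+\frac{|\lambda|}{2}}\prod_i[m_i(\lambda)]}. \]

\begin{definition}
{\rm On the partitions whose even parts have even multiplicity, let
\[ P_O(\lambda)=\tfrac12\,\ell^{o(\lambda)/2}\,\mathrm{wt}(\lambda). \]
On the partitions whose odd parts have even multiplicity, let
\[ P_{Sp}(\lambda)=\ell^{-o(\lambda)/2}\,\mathrm{wt}(\lambda). \]
Let $R^e$ and $R^o$ be the restrictions of $\ell^{l(\lambda)}P_{Sp}(\lambda)$ to even and to odd $l(\lambda)$ respectively. All four measures are zero on other partitions.}
\end{definition}

These are limit laws, as the dimension grows, for the sizes of the Jordan blocks with eigenvalue $1$ of a random matrix over $\F_\ell$. The measure $P_O$ belongs to the orthogonal groups in odd characteristic \cite{F1}, and $P_{Sp}$ to the symplectic groups \cite{F1}, \cite{FG}. For $\ell=2$, $R^e$ and $R^o$ are the measures $R^e_{(1,2)}$ and $R^o_{(1,2)}$ of \cite{FST}. They belong to $\Omega^\pm_{2N}(2)$ and to its non-trivial coset in $O^\pm_{2N}(2)$, and their average is the measure $R_{(1,2)}$ of \cite{FST}.

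The next lemma links them with skew-Hermitian matrices. Random Hermitian matrices over ramified rings were studied by Lee \cite{Le}, and Markov chains for these four measures appear in \cite{F1} and \cite{FST}.

\begin{lemma} \label{chain}
Choose $m$ at random, and then choose $M$ from Haar measure on the skew-Hermitian $m\times m$ matrices with entries in $\omega\OO$. The kernel of $M$ on $(\OO[1/\ell]/\OO)^m$ is almost surely finite. Let $\lambda$ be its type.

{\rm (i)} If $\ell$ is odd and $m$ has law $\pi/2$, then $\lambda$ has law $P_O$.

{\rm (ii)} If $\ell=2$ and $m$ has law $\pi_{Sp}$, then $\lambda$ has law $P_{Sp}$.

{\rm (iii)} If $\ell=2$ and $m$ has law $\pi$ on the even, respectively odd, integers, then $\lambda$ has law $R^e$, respectively $R^o$.
\end{lemma}

\begin{proof}
Suppose that $M$ is Haar distributed among the skew-Hermitian matrices with entries in $\omega^i\OO$, where $i\geq1$. By (\ref{skew}), the reduction of $\omega^{-i}M$ is a uniform symmetric matrix if $i\equiv\ell\pmod2$, and a uniform alternating matrix otherwise. Condition on this reduction, and split off a block lifting its nondegenerate part. The Schur complement is a translate of a Haar distributed block by an independent skew-Hermitian matrix. So it is Haar distributed, with entries in $\omega^{i+1}\OO$.

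Thus $\lambda_1'=m$, and $\lambda_{i+1}'$ is the corank of a uniform symmetric or alternating matrix of size $\lambda_i'$. The chain reaches $0$, because a symmetric matrix is invertible with probability at least $c_\ell$. By the classical counts, a matrix of size $a$ has corank $b$ with probability
\[ \ell^{-\binom b2-b}\frac{(a)}{(b)[a-b]}\qquad\text{or}\qquad\ell^{-\binom b2}\frac{(a)}{(b)[a-b]} \]
in the symmetric and alternating cases respectively, where $a-b$ must be even in the second case. Multiply these over all $i$, together with the initial law. The factors $(\lambda_i')$ cancel. The stated formulas follow from
\[ \sum_{i\text{ odd}}\lambda_i'=\frac{|\lambda|+o(\lambda)}2,\qquad\sum_{i\text{ even}}\lambda_i'=\frac{|\lambda|-o(\lambda)}2. \qedhere \]
\end{proof}

\subsection{Main results}

\begin{theorem} \label{main}
Let $n\geq3$ be a power of a prime $\ell$, and let $E/\Q$ be an elliptic curve with surjective mod $\ell$ representation. If $\ell=2$, assume that $\Delta$ is not a square in $\Q(\mu_n)$. Choose $\chi$ uniformly among the primitive Dirichlet characters of order $n$ and conductor at most $H$. Then $\Sel(\chi)$ is finite with probability tending to one, and for every partition $\lambda$,
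\[ \lim_{H\to\infty}\Prob\Bigl(\Sha(E^\chi)[\ell^\infty]\cong\bigoplus_i\OO/\omega^{\lambda_i}\Bigr)=
\begin{cases}P_O(\lambda)&\text{if $\ell$ is odd,}\\ P_{Sp}(\lambda)&\text{if $\ell=2$.}\end{cases} \]
\end{theorem}

\begin{proof}
By Proposition \ref{cells}, almost all members of $\XX_1(H)$ lie in cells, and these have order $n$. If $k>\lambda_1$, then $\Sel(\chi)$ is finite of type $\lambda$ exactly when $\lambda_i'(\chi)=\lambda_i'$ for all $i\leq k$. By Propositions \ref{col1} and \ref{col2} and Lemma \ref{chain}, the probability of this event tends to the stated value. These values add up to one, so $\Sel(\chi)$ is finite with probability tending to one.
\end{proof}

\begin{theorem} \label{main2}
Let $n\geq4$ be a power of $2$, and let $E/\Q$ have surjective mod $2$ representation. Choose $\chi$ uniformly among the characters of $\XX_2(H)$ which are trivial at all places of $S_0$. As $H\to\infty$, the group $\Sel(\chi)$ is finite with probability tending to one, and the type of $\Sha(E^\chi)[2^\infty]$ has the limiting law

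{\rm (i)} $R^e_{(1,2)}$, if $E$ is orthogonal and $\dim\Sel_2(E/\Q)$ is even;

{\rm (ii)} $R^o_{(1,2)}$, if $E$ is orthogonal and $\dim\Sel_2(E/\Q)$ is odd;

{\rm (iii)} $P_{Sp}$, if $E$ is not orthogonal.
\end{theorem}

\begin{proof}
Being trivial at $S_0$ is a property of the cell. So the previous proof applies, once we know that these characters make up a positive proportion of $\XX_2(H)$.

Fix $\chi_s$ and the $r$ intervals, with $r\asymp\log\LL$, but do not fix the classes. The restrictions of the $\psi_i$ to $S_0$ are then independent elements of the finite group $\prod_{v\in S_0}\Hom(G_v,\mu_n)$. By Chebotarev's theorem for $K_{S_0}$, each has law within $O(1/\LL)$ of one fixed law. This law gives positive mass to the identity. Its support generates a subgroup $J$ containing the restriction of every member of $\XX_2$. Since $r\to\infty$, the character $\chi$ is trivial at $S_0$ with probability tending to $1/|J|$.
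\end{proof}

{\it Remark:} By Serre's theorem \cite{Se}, the hypotheses of Theorem \ref{main} hold for all large $\ell$ if $E$ has no complex multiplication. The proofs give no rate of convergence, and we make no assertion about the values $L(E,\chi,1)$.

\section{Enumerative applications} \label{applications}

In the first two examples, $E$ and $n$ are as in Theorem \ref{main}.

\subsection{Example 1: Ranks over cyclic fields}

Let $K$ be the cyclic field cut out by $\chi$, and let $K'$ be its subfield of index $\ell$. The rank of $E^\chi(\Q)$ is $\rank E(K)-\rank E(K')$ (see \cite{MRS}). Each field comes from the same number of characters, so Theorem \ref{main} gives the following.

\begin{cor}
One has $\rank E(K)=\rank E(K')$ for a set of density one of cyclic fields $K$ of degree $n$, ordered by conductor.
\end{cor}

For odd prime $n$ this is the statement about ranks mentioned in the introduction. For $n=4$ it says that $E$ almost always has the same rank over a cyclic quartic field as over its quadratic subfield.

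\subsection{Example 2: The order of the Tate--Shafarevich group}

Stein \cite{Ste} used twists of odd prime order to find Tate--Shafarevich groups whose odd part has nonsquare order. We can now say how common this is.

\begin{cor}
For $h\geq0$ put $a_h=c_\ell\,\ell^{-h}\prod_{i=1}^h(1-\ell^{-2i})^{-1}$.

{\rm (i)} If $\ell$ is odd, then $\Sha(E^\chi)[\ell^\infty]$ has each of the orders $\ell^{2h}$ and $\ell^{2h+1}$ with limiting probability $a_h/2$. In particular its order is a nonsquare for half of all $\chi$.

{\rm (ii)} If $\ell=2$, it has order $4^h$ with limiting probability $a_h$.
\end{cor}

\begin{proof}
The normalizations of the measures $P_{O,u}$ and $P_{Sp,u}$ of \cite{F1} are the identities
\[ \sum_\lambda P_{Sp}(\lambda)u^{|\lambda|}=\frac{c_\ell}{\prod_{i\geq1}(1-u^2\ell^{1-2i})}=\frac2{1+u}\sum_\lambda P_O(\lambda)u^{|\lambda|}. \]
By Euler's identity the middle expression is $\sum_ha_hu^{2h}$.
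\end{proof}

For cubic twists, for instance, $\Sha(E^\chi)[3^\infty]$ has order $1$, $3$ and $9$ with probabilities about $0.3195$, $0.3195$ and $0.1198$.

\subsection{Example 3: Quartic twists of Mordell curves}

Finally we show that cases (i) and (ii) of Theorem \ref{main2} both occur.

\begin{lemma}
If $b\in\Q^\times$ is not a cube, then the curve $y^2=x^3+b$ has surjective mod $2$ representation and is orthogonal.
\end{lemma}

\begin{proof}
The first claim holds because $\Q(T)=\Q(\mu_3,b^{1/3})$. Let $\Theta$ be the theta group of the divisor $2\cdot O$, a central extension of $T$ by the multiplicative group. The quadratic form given by its connecting map vanishes on Kummer images \cite[\S4]{PR}. The group $\Theta$ acts on a two-dimensional space of sections, and its elements of determinant one form a $G$-stable quaternion group $Q_8$.

The automorphisms of $E$ of order three give a subgroup of order three in $\mathrm{Aut}(Q_8)\cong S_4$, normalized by the image of $G$. So $G$ acts through a complement $S_3$ to the inner automorphisms. All such complements are conjugate under inner automorphisms. Hence $Q_8$ is isomorphic, as an extension of $T$ with $G$-action, to the Heisenberg group which defines $\varphi_v$. The two quadratic forms therefore agree.
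\end{proof}

For these curves $\Q(\sqrt\Delta)=\Q(\sqrt{-3})$. The $2$-Selmer group has dimension $0$ for $b=4$ and dimension $1$ for $b=2$; these are the curves 108a1 and 1728a1 of Cremona's tables. Theorem \ref{main2} now gives the following.

\begin{cor}
Let $\chi$ range over the products of characters of order $4$ modulo distinct primes $p\equiv1\pmod{12}$, subject to $\chi(-1)=\chi(2)=\chi(3)=1$, and ordered by conductor. The type of the $\Z_2[i]$-module $\Sha(E^\chi)[2^\infty]$ has limiting law $R^e_{(1,2)}$ if $E$ is $y^2=x^3+4$, and $R^o_{(1,2)}$ if $E$ is $y^2=x^3+2$. If the curve is chosen from these two by a fair coin, the limiting law is the Fulman--Saxl--Tiep measure $R_{(1,2)}$.
\end{cor}

\end{document}
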